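# On joint testing conditions for maximal functions and singular integrals in weighted $L^p$ spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Nazarov, Treil and Volberg, four testing conditions decide the joint two weight $L^2$ boundedness of the Hilbert transform and two maximal operators. We prove this characterization for every $1<p<\infty$, every Calderón–Zygmund operator on $\mathbb R^n$ and arbitrary weights. Two of the four conditions already give the weak type inequality. Thus the obstruction which Reguera and Scurry used to disprove the $L^p$ Muckenhoupt–Wheeden conjecture is the only one. A variant of their weights shows that the strong type result does not extend to maximal truncations.

## 1. Introduction

Two weight inequalities for singular integrals are much less understood in $L^p$ than in $L^2$. We study the joint validity of

$$T(\cdot\,\sigma):L^p(\sigma)\to L^p(\omega),\tag{1.1}$$
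$$M(\cdot\,\sigma):L^p(\sigma)\to L^p(\omega),\tag{1.2}$$
$$M(\cdot\,\omega):L^{p'}(\omega)\to L^{p'}(\sigma),\tag{1.3}$$

where $T$ is a Calderón–Zygmund operator and $M$ is the Hardy–Littlewood maximal operator. Let $\mathfrak M$ and $\mathfrak T$ be the best constants such that, for all cubes $Q$,

$$\int_Q M(1_Q\sigma)^p\,\omega\le\mathfrak M^p\sigma(Q),\qquad \int_Q|T(1_Q\sigma)|^p\,\omega\le\mathfrak T^p\sigma(Q).\tag{1.4}$$

Define $\mathfrak M^*$ and $\mathfrak T^*$ by replacing $(T,\sigma,\omega,p)$ with $(T^*,\omega,\sigma,p')$. By Sawyer's theorem [S1], the norms in (1.2) and (1.3) are comparable to $\mathfrak M$ and $\mathfrak M^*$.

Muckenhoupt and Wheeden conjectured that (1.2) and (1.3) imply (1.1). Reguera and Scurry [RS] disproved this with weights that violate a testing condition for the Hilbert transform. For $p=2$ nothing else can go wrong. This is the theorem of Nazarov, Treil and Volberg [NTV]; see [PTV] for general operators. Its proof rests on orthogonality, and to our knowledge the following has remained open even for the Hilbert transform.

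**1.5. Problem** ($L^p$ Nazarov–Treil–Volberg). *Let $p\ne2$ and assume (1.2) and (1.3). Is (1.1) equivalent to $\mathfrak T+\mathfrak T^*<\infty$?*

The answer is yes. In the statements below, $T_\sharp$ is the maximal truncation of $T$. Precise conventions are given in Section 2.

**1.6. Theorem.** *Let $1<p<\infty$, let $T$ be a Calderón–Zygmund operator on $\mathbb R^n$, and let $\sigma,\omega$ be weights. Then*
$$\|T(\cdot\,\sigma)\|_{L^p(\sigma)\to L^p(\omega)}\lesssim\mathfrak M+\mathfrak M^*+\mathfrak T+\mathfrak T^*.$$
*Hence (1.1)–(1.3) hold together if and only if these four constants are finite.*

**1.7. Theorem.** *In the same generality,*
$$\|T_\sharp(\cdot\,\sigma)\|_{L^p(\sigma)\to L^{p,\infty}(\omega)}\lesssim\mathfrak M^*+\mathfrak T^*.$$
*Hence, under (1.3), each of $T(\cdot\,\sigma)$ and $T_\sharp(\cdot\,\sigma)$ is of weak type $(p,p)$ if and only if $\mathfrak T^*<\infty$.*

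**1.8. Theorem.** *Let $1<p<\infty$. There are weights on $\mathbb R$ for which (1.1)–(1.3) hold with $T$ the Hilbert transform $H$, while $H_\sharp(\cdot\,\sigma)$ is unbounded from $L^p(\sigma)$ to $L^p(\omega)$.*

The closest earlier work is that of Lacey, Sawyer and Uriarte-Tuero [LSU]. They characterize the weak type of $T_\sharp$ by an estimate for $\int_QT_\sharp(1_Qf\sigma)\,\omega$ over *all* $f\in L^p(\sigma)$. Their strong type theorem assumes (1.2), (1.3) and that $\sigma$ is doubling, and it also tests all bounded functions. See [ASU] for the passage from weak to strong type with doubling weights. Our theorems test only indicators of cubes and need no doubling. Theorem 1.7 appears to be new also for $p=2$.

Without the maximal operators the situation is different. For $H$ and $p=2$ they can be replaced by an $A_2$ condition [LSSU, L1]; see [LSSW] for recent work in higher dimensions. For $p\neq2$ this replacement is impossible [ALSU1, ALSU2], and vector-valued testing conditions have been proposed instead [HV].

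The weights of Theorem 1.8 adapt the construction of [RS], which builds on Reguera [R] and Reguera–Thiele [RT]. There a weight $w$ is built in generations, $Mw$ is essentially constant on each generation, and $|Hw|$ is much larger than $Mw$ on certain residual intervals. A similar structure appears in Section 3. The level sets of $Mw$ divide *any* weight into generations. If $T$ is cut along them, the distribution of $Th$ with respect to $w$ can be read from $T^*w$ on the support of $h$, at the price of $\int|h|Mw$.

We also borrow several techniques:

- Burkholder's method of pathwise inequalities;
- the stopping time of Lacey [L2];
- the grouping of sparse cubes by their averages, as in [DLR];
- the level set argument of Sawyer [S2], in the form used in [LSU];
- parallel stopping cubes (see [H]), with mass spread over dyadic parents as in [LMP].

Section 2 collects the background, and Section 3 constructs the generations. Sections 4, 5 and 6 prove Theorems 1.7, 1.6 and 1.8, in that order.

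## 2. Basic concepts

Weights are non-negative and locally integrable, and they may vanish on sets of positive measure. We write $|x|=\max_i|x_i|$. A cube $Q$ has sides parallel to the axes, side length $\ell(Q)$ and center $x_Q$. The Lebesgue average of $h$ over $Q$ is $\langle h\rangle_Q$.

A Calderón–Zygmund operator is bounded on $L^2(dx)$ and has a kernel which, for some $0<\delta\le1$ and all $|x-x'|\le|x-y|/2$, satisfies
$$|K(x,y)|\lesssim\frac1{|x-y|^{n}},\qquad |K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\lesssim\frac{|x-x'|^\delta}{|x-y|^{n+\delta}}.$$
Implied constants depend only on $n$, $p$, $\delta$, these kernel constants and $\|T\|_{L^2\to L^2}$. By taking real and imaginary parts, we may assume that kernels and functions are real.

Fix a Lipschitz nondecreasing $\eta$ with $\eta=0$ on $[0,\frac12]$ and $\eta=1$ on $[1,\infty]$. Put
$$T_th(x)=\int K(x,y)\,\eta\Big(\frac{|x-y|}t\Big)h(y)\,dy,\qquad T_\sharp h=\sup_{t>0}|T_th|,$$
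$$M_th(x)=\sup_{s\ge t}s^{-n}\int_{|x-y|\le s}|h|.$$
As is customary, weighted inequalities for $T$ are understood uniformly over the truncations $T_a-T_b$. These are Calderón–Zygmund operators with uniform constants. So in Sections 3–5 we assume that $K$ vanishes unless $\epsilon_0\le|x-y|\le R_0$, and we obtain bounds independent of $\epsilon_0$ and $R_0$. Then $T_t=T$ for $0\le t\le\epsilon_0$.

**2.1. Remark.** For a principal value operator it is enough to test the untruncated operator. If $t>\ell(Q)/3$, then $|T_t(1_Q\sigma)|\lesssim M(1_Q\sigma)$ on $Q$. Otherwise divide $Q$ into equal cubes $I$ with $t\le\ell(I)\le\min\{2t,\ell(Q)/3\}$. Choose cubes $I'$ of side $3\ell(I)$ with $Q\cap3I\subset I'\subset Q$. They have bounded overlap, and on $I$,
$$T_t(1_Q\sigma)=T(1_Q\sigma)-T(1_{I'}\sigma)+O(M(1_Q\sigma)).$$
So the truncations have testing constants $\lesssim\mathfrak T+\mathfrak M$. The resulting norm bounds pass back to $T$ by Fatou's lemma.

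We use the following classical facts. The operators $M$, $T_\sharp$ and $(T^*)_\sharp$ are of weak type $(1,1)$ for Lebesgue measure. The Fefferman–Stein inequality [FS] states that
$$w\{Mh>1\}\lesssim\int|h|\,Mw.\tag{2.2}$$
Muckenhoupt's theorem [M] gives the first inequality in
$$\|M(\cdot\,\sigma)\|_{L^p(\sigma)\to L^{p,\infty}(\omega)}\lesssim\sup_Q\frac{\omega(Q)^{1/p}\sigma(Q)^{1/p'}}{|Q|}\le\mathfrak M^*.\tag{2.3}$$
If $|x-x'|\lesssim t\approx t'$, the kernel estimates give
$$|T_th(x)-T_{t'}h(x')|\lesssim\Big(\frac{|x-x'|+|t-t'|}t\Big)^\delta M_th(x).\tag{2.4}$$
Splitting $w$ at $3Q$ and using the weak type of $M$ gives, for $|x-x_Q|\lesssim\ell(Q)$,
$$M_{\ell(Q)}w(x)\approx\inf_QMw,\qquad|Q\cap\{Mw>\lambda\}|\lesssim\frac{|Q|}\lambda\inf_QMw.\tag{2.5}$$

A family of cubes, any two of which are nested or disjoint, is *$\mu$-sparse* if there are disjoint sets $E_Q\subset Q$ with $\mu(E_Q)\gtrsim\mu(Q)$. Let $M_\mu$ be the maximal operator of $\mu$-averages over this family, or over a dyadic grid containing it. For $1<s<\infty$ and $\lambda_Q\ge0$, the maximal theorem and duality give
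$$\sum_Q\big(\inf_QM_\mu k\big)^s\mu(Q)\lesssim\|k\|_{L^s(\mu)}^s,\qquad\Big\|\sum_Q\lambda_Q1_Q\Big\|^s_{L^s(\mu)}\lesssim\sum_Q\lambda_Q^s\,\mu(Q).\tag{2.6}$$

Finally, *Whitney cubes* of a bounded open set $U$ are dyadic cubes $W$ that partition $U$, with $\ell(W)\approx\operatorname{dist}(W,U^c)$, such that the cubes $15W$ lie in $U$ and have bounded overlap.

## 3. Construction of the generations of a weight

Fix $h\in L^1$ and a nonzero weight $w$, both supported in a cube $P$. For $j\in\mathbb Z$ put
$$\Omega=\{Mh>1\},\qquad O_j=\{Mw>2^j\},$$
$$r_\infty(x)=\tfrac14\operatorname{dist}(x,\Omega^c),\qquad r_j(x)=\max\{\tfrac14\operatorname{dist}(x,O_j^c),\,r_\infty(x)\}.$$
These radii are $\frac14$-Lipschitz and decrease with $j$. By their definition,
$$M_th(x)\lesssim1\quad\text{and}\quad M_tw(x)\lesssim2^j\qquad\text{if }t>0\text{ and }t\ge r_j(x).\tag{3.1}$$
The $j$-th generation at $x$ consists of the scales between $r_{j+1}(x)$ and $r_j(x)$. Define
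$$u_j(x)=T_{r_j(x)}h(x),\qquad Z_j(x)=T^*_{r_j(x)}w(x),$$
$$c_j(x)=\sup_{r_{j+1}(x)\le t\le r_j(x)}|T_th(x)-u_j(x)|,$$
and define $Z_\infty$ in the same way from $r_\infty$.

Choose $j_0$ so negative that $r_{j_0}\ge2R_0$ on $P$. Then $u_{j_0}=Z_{j_0}=0$ on $P$. Since $|O_j|\to0$, we can choose $j_1>j_0$ with $\operatorname{dist}(\cdot,O_{j_1}^c)\le\epsilon_0$ everywhere. Then $Z_{j_1}=Z_\infty$. Sums over $j$ run over $j_0\le j<j_1$.

The first lemma passes from $Th$ to $T^*w$.

**3.2. Lemma.** *We have*
$$w\{T_\sharp h>3\}\lesssim\int|h|\,(Mw+|Z_\infty|)+\mathcal E,\qquad\text{where }\ \mathcal E=\sum_j\int c_j^2\,w+\sum_j\int|h|\,c_j\,|Z_{j+1}|.$$

*Proof.* On $P\setminus\Omega$ we have $T_\sharp h\le\max_{j_0\le j\le j_1}|u_j|+\max_jc_j$. We may use (2.2) for $\Omega$, use Chebyshev's inequality for the $c_j$, and replace $h$ by $-h$. So it suffices to estimate $w\{m_{j_1}>2\}$, where $m_j=\max_{j_0\le i\le j}u_i$.

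Let $\varphi(s)=s^2/(1+s^2)$ and
$$\Psi(u,m)=\varphi(u)+\varphi(m)\varphi(m-u).$$
This function is non-negative, vanishes at the origin, and has bounded first and second derivatives. It satisfies $|\partial_m\Psi|\lesssim|m-u|$. If $m\ge2$, then $|u|\ge1$ or $m-u\ge1$, so $\Psi\ge\frac25$.

Put $d_j=u_{j+1}-u_j$ and $a_j=\partial_u\Psi(u_j,m_j)$. We have $0\le m_{j+1}-m_j\le|d_j|$, and $m_{j+1}>m_j$ forces $0\le m_j-u_j\le d_j$. Taylor's formula therefore gives
$$\Psi(u_{j+1},m_{j+1})-\Psi(u_j,m_j)\le a_jd_j+Cd_j^2.$$
Summing and integrating,
$$\tfrac25\,w\{m_{j_1}>2\}\le\sum_j\int a_jd_j\,w+C\sum_j\int c_j^2\,w.\tag{3.3}$$
Note also that $|a_j|\lesssim1$ and $|a_{j+1}-a_j|\lesssim c_j$.

We claim that
$$\sum_j\Big|\int a_jd_j\,w-\int h\,a_j\,(Z_{j+1}-Z_j)\Big|\lesssim\int|h|\,Mw.\tag{3.4}$$
For $x\ne y$ write
$$\chi_j(z)=\eta\Big(\frac{|x-y|}{r_{j+1}(z)}\Big)-\eta\Big(\frac{|x-y|}{r_j(z)}\Big).$$
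The $j$-th difference in (3.4) equals
$$\iint K(x,y)\,\big[a_j(x)\chi_j(x)-a_j(y)\chi_j(y)\big]\,h(y)\,w(x)\,dx\,dy.$$
Let $\theta_j=(|x-y|/r_j(y))^\delta$ if $|x-y|\le2r_j(y)$, and $\theta_j=0$ otherwise.

If $|x-y|>2r_j(y)$, then also $|x-y|>r_j(x)$, so $\chi_j(x)=\chi_j(y)=0$. If $|x-y|\le2r_j(y)$, then for all $i\le j$,
$$|r_i(x)-r_i(y)|\le|x-y|/4\le r_i(y)/2.$$
By (2.4) and (3.1), $|u_i(x)-u_i(y)|\lesssim\theta_j$ for all $i\le j$. Hence $|a_j(x)-a_j(y)|\lesssim\theta_j$. The same two cases show that
$$\Big|\eta\Big(\frac{|x-y|}{r_j(x)}\Big)-\eta\Big(\frac{|x-y|}{r_j(y)}\Big)\Big|\lesssim\theta_j.$$
Thus the square bracket is $O(\theta_j+\theta_{j+1})$.

The bracket vanishes if $y\notin O_j$. In that case $r_j(y)=r_{j+1}(y)=r_\infty(y)$, and for $|x-y|\le2r_\infty(y)$ we have
$$\tfrac14\operatorname{dist}(x,O_j^c)\le\tfrac14|x-y|\le\tfrac12r_\infty(y)\le r_\infty(x),$$
so that $r_j(x)=r_{j+1}(x)$ as well.

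Splitting into annuli and using (3.1), we get, with $\tau=\delta/(2n)$,
$$\int\frac{\theta_j+\theta_{j+1}}{|x-y|^n}\,w(x)\,dx\lesssim\sum_{i\ge0}2^{-i\delta}\min\{2^{in+j},Mw(y)\}\lesssim2^{j\tau}Mw(y)^{1-\tau}.$$
The sum over those $j$ with $2^j<Mw(y)$ is $O(Mw(y))$. This proves (3.4).

Finally, summation by parts gives, on $P$,
$$\Big|\sum_ja_j(Z_{j+1}-Z_j)\Big|=\Big|a_{j_1}Z_\infty-\sum_j(a_{j+1}-a_j)Z_{j+1}\Big|\lesssim|Z_\infty|+\sum_jc_j|Z_{j+1}|.$$
Together with (3.3) and (3.4), this proves the lemma. ∎

The second lemma estimates $\mathcal E$. For a cube $Q$ put
$$\alpha_Q=\langle|h|\rangle_{3Q},\qquad\zeta(Q)=|T^*_{\ell(Q)}w(x_Q)|+\inf_QMw.$$
By (2.4) and (2.5), $\zeta(Q)\approx\zeta(3Q)$, and $|T_t^*w|\lesssim\zeta(Q)$ on $Q$ whenever $t\approx\ell(Q)$.

**3.5. Lemma.** *There is a family $\mathcal S$ of dyadic cubes such that $\alpha_Q\lesssim1$ for $Q\in\mathcal S$,*
$$\sum_{Q\in\mathcal S,\ Q\subset R}|Q|\lesssim|R|\quad\text{for every dyadic cube }R,\tag{3.6}$$
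*and*
$$\mathcal E\lesssim\sum_{Q\in\mathcal S}\alpha_Q^2\,|Q|\,\zeta(Q).$$

*Proof.* Fix $j$. Start with the maximal dyadic cubes $W$ such that $\operatorname{dist}(W,O_j^c)\ge\ell(W)$. They partition $O_j$. If $c_j(x)\ne0$, then $r_j(x)>r_\infty(x)$. So $x$ lies in some $W$, and $r_j(x)\le\ell(W)$ by maximality.

Given a selected cube $Q$, let $B_Q$ be the set of points of $Q$ at which
$$T_\sharp(h1_{3Q})+M(h1_{3Q})>\Lambda\alpha_Q\quad\text{or}\quad(T^*)_\sharp(w1_{3Q})+M(w1_{3Q})>\Lambda\langle w\rangle_{3Q}.$$
For a large constant $\Lambda$ we have $|B_Q|\le|Q|/2$. Select, as the children of $Q$, the maximal dyadic cubes contained in $B_Q$, and iterate. The selected cubes form a Lebesgue sparse family.

Let $x\in Q$. Let $s$ be the side length of the child containing $x$, with $s=0$ if there is none. Every dyadic cube with $x\in I\subset Q$ and $\ell(I)>s$ contains a point outside $B_Q$. Hence (2.4) gives $|T_t(h1_{3Q})(x)|\lesssim\alpha_Q$ for $s\le t\le\ell(Q)$. In that range $T_t(h1_{(3Q)^c})(x)$ does not depend on $t$. Arguing in the same way for $w$, we obtain
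$$\operatorname*{osc}_{s\le t\le\ell(Q)}T_th(x)\lesssim\alpha_Q,\qquad\operatorname*{osc}_{s\le t\le\ell(Q)}T_t^*w(x)\lesssim\langle w\rangle_{3Q}.\tag{3.7}$$

Let $\mathcal S_j$ consist of the selected cubes $Q$ that contain a point $x$ with $r_{j+1}(x)\le\ell(Q)$. By (3.1), (2.5) and $Q\subset O_j$,
$$\alpha_Q\lesssim1,\qquad\langle w\rangle_{3Q}\lesssim\inf_QMw\approx2^j\qquad(Q\in\mathcal S_j).\tag{3.8}$$
By (3.7), $c_j(x)\lesssim\sum\alpha_Q$, where the sum is over $Q\in\mathcal S_j$ with $x\in Q$ and $\ell(Q)\ge r_{j+1}(x)$. For each such $Q$, (3.7) and (3.8) give
$$|Z_{j+1}(x)|\lesssim\zeta(Q)+2^j\,\#\{Q'\in\mathcal S_j:x\in Q'\subset Q\}.$$
Consequently, with all sums taken over $\mathcal S_j$,
$$\int c_j^2\,w+\int|h|\,c_j\,|Z_{j+1}|\lesssim\sum_Q\alpha_Q^2|Q|\,\zeta(Q)+2^j\sum_{Q'\subset Q}\alpha_Q\alpha_{Q'}|Q'|.$$
The double sum is at most $\|\sum\alpha_Q1_Q\|_2^2$, which is $\lesssim\sum\alpha_Q^2|Q|$ by (2.6). Since $2^j\le\zeta(Q)$, the second term is dominated by the first.

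Put $\mathcal S=\bigcup_j\mathcal S_j$. By (3.8), each cube belongs to boundedly many $\mathcal S_j$, so the bound for $\mathcal E$ follows. If $\mathcal S_j$ has a cube inside $R$, then $2^j\gtrsim\inf_RMw$. By sparseness and (2.5),
$$\sum_{Q\in\mathcal S_j,\ Q\subset R}|Q|\le2\,|R\cap O_j|\lesssim2^{-j}|R|\inf_RMw.$$
Summing over these $j$ gives (3.6). ∎

## 4. Weak type case: Proof of Theorem 1.7

Multiplying $\sigma$ by a constant, we may assume that $\mathfrak M^*+\mathfrak T^*\le1$. In this section $\|f\|$ is the norm in $L^p(\sigma)$.

### The local estimate

**4.1. Proposition.** *If $f$ is bounded and supported in a cube $Q_0$, then for $\lambda>0$,*
$$\omega\{x\in Q_0:T_\sharp(f\sigma)(x)>\lambda\}\lesssim\lambda^{-1}\|f\|\,\omega(5Q_0)^{1/p'}+\lambda^{-p}\|f\|^p.$$

*Proof.* By homogeneity take $\lambda=3$. Apply Section 3 with $h=f\sigma$ and $w=\omega1_{5Q_0}$. Put
$$V=Mw+|T^*w|,\qquad X=\int|h|\,V.$$
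Testing on $5Q_0$ gives $X\le\|f\|\,\omega(5Q_0)^{1/p'}$. By Lemma 3.2 and Young's inequality, it suffices to prove
$$\int|h||Z_\infty|+\mathcal E\lesssim X+\|f\|X^{1/p'}.\tag{4.2}$$

We first show that for every cube $Q$ and measurable $E\subset Q$,
$$\zeta(Q)\int_E|h|\lesssim\int_E|h|\,V+\|f1_E\|\,w(3Q)^{1/p'}.\tag{4.3}$$
We may assume that $Q$ meets $Q_0$. If $\ell(Q)>\ell(Q_0)$, then $\zeta(Q)\lesssim w(\mathbb R^n)/|Q|\lesssim Mw$ on $Q_0$, which suffices. Otherwise $3Q\subset5Q_0$, so $w1_{3Q}=\omega1_{3Q}$. By (2.4), for $y\in Q$,
$$\zeta(Q)\lesssim|T^*(w1_{(3Q)^c})(y)|+Mw(y)\le V(y)+|T^*(\omega1_{3Q})(y)|.$$
Hölder's inequality and testing on $3Q$ now give (4.3).

Outside $\Omega$ we have $Z_\infty=T^*w$. On a Whitney cube $W$ of $\Omega$ we have $|Z_\infty|\lesssim\zeta(W)$. Summing (4.3) over these cubes and using (2.2),
$$\int|h||Z_\infty|\lesssim X+\|f\|\,w(\Omega)^{1/p'}\lesssim X+\|f\|X^{1/p'}.$$

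For $\mathcal E$ we use Lemma 3.5. The triples of dyadic cubes can be divided into $3^n$ classes such that two cubes of the same class are nested or disjoint [LN]. Fix one class. Let $\mathcal S^k$ consist of the $Q\in\mathcal S$ whose triple is in this class and for which $2^{-k-1}<\alpha_Q\le2^{-k}$. Only $k\ge-C$ occur.

For $Q\in\mathcal S^k$, let $D_m$ be the union of the $m$-th generation descendants of $3Q$ among the triples of cubes of $\mathcal S^k$. By (3.6), $m|D_m|\lesssim|Q|$. Also $\int_{D_m}|h|\le2^{-k}|D_m|$. So for a large constant $m$, the sets $E_Q=3Q\setminus D_m$ satisfy
$$\int_{E_Q}|h|\approx2^{-k}|Q|,\qquad\sum_{Q\in\mathcal S^k}1_{E_Q}\le m.$$
In particular,
$$\sum_{Q\in\mathcal S^k}w(9Q)\lesssim2^k\sum_{Q\in\mathcal S^k}\int_{E_Q}|h|\,Mw\lesssim2^kX.$$
Apply (4.3) to $E_Q\subset3Q$ and use Hölder's inequality:
$$\sum_{Q\in\mathcal S^k}\alpha_Q^2|Q|\,\zeta(Q)\lesssim2^{-k}\sum_{Q\in\mathcal S^k}\zeta(3Q)\int_{E_Q}|h|\lesssim2^{-k}X+2^{-k/p}\|f\|X^{1/p'}.$$
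Summing over $k\ge-C$ proves (4.2). ∎

### The global estimate

Let $f$ be bounded with compact support, and put $h=f\sigma$. Since $K$ is truncated, $T_\sharp h$ is bounded and has compact support. Hence the sets $U_\lambda=\{T_\sharp h>\lambda\}$ are open and bounded, and
$$\Theta=\sup_{\lambda>0}\lambda^p\omega(U_\lambda)<\infty.$$

Let $W$ be a Whitney cube of $U_\lambda$ and let $x\in W$. With $s=\max\{t,\ell(W)\}$ we have
$$T_t(h1_{(3W)^c})(x)=T_sh(x)+O(Mh(x)).$$
Using (2.4) to compare with a nearest point of $U_\lambda^c$, we get
$$T_\sharp(h1_{(3W)^c})(x)\le\lambda+CMh(x).$$
So at each point of $W\cap U_{2\lambda}$, either $Mh>\lambda/(2C)$ or $T_\sharp(h1_{3W})>\lambda/2$.

We treat the first case by (2.3), and the second by Proposition 4.1 with $Q_0=3W$. The cubes $15W\subset U_\lambda$ have bounded overlap, so Hölder's inequality gives
$$\omega(U_{2\lambda})\lesssim\lambda^{-p}\|f\|^p+\lambda^{-1}\|f\|\,\omega(U_\lambda)^{1/p'}.$$
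Thus $\Theta\lesssim\|f\|^p+\|f\|\,\Theta^{1/p'}$, and so $\Theta\lesssim\|f\|^p$. General $f$ follow by approximation.

Conversely, Kolmogorov's inequality states that
$$\int_Q|u|\,\omega\le p'\|u\|_{L^{p,\infty}(\omega)}\,\omega(Q)^{1/p'}.\tag{4.4}$$
By duality, it bounds $\mathfrak T^*$ by a multiple of the weak type norm of $T(\cdot\,\sigma)$. This completes the proof of Theorem 1.7. ∎

## 5. Strong type case: Proof of Theorem 1.6

The four conditions are clearly necessary. Assume $\mathfrak M+\mathfrak M^*+\mathfrak T+\mathfrak T^*\le1$, and write
$$\mathcal T\phi=|T(\phi\sigma)|+M(\phi\sigma).$$
By Theorem 1.7, $T^*(\cdot\,\omega)$ maps $L^{p'}(\omega)$ to $L^{p',\infty}(\sigma)$. Duality, Kolmogorov's inequality and Sawyer's theorem then give
$$\|\mathcal T\phi\|_{L^p(\omega)}\lesssim\sigma(Q)^{1/p}\qquad\text{whenever }|\phi|\le1_Q.\tag{5.1}$$
The dual statement holds as well.

By density it suffices to estimate $\int T(f\sigma)\,g\,\omega$ when $f,g\ge0$ are supported in a cube $Q_0$ and are constant on its dyadic subcubes of some fixed size. In this section dyadic cubes are those of $Q_0$, and $\hat Q$ is the parent of $Q$.

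### Decomposition of the functions

Let $a_Q=\sigma(Q)^{-1}\int_Qf\sigma$, with $a_Q=0$ if $\sigma(Q)=0$. We build a finite family $\mathcal F$, starting from $Q_0$. Given $F\in\mathcal F$, let $\mathcal A$ be the maximal dyadic cubes $A\subset F$ with $a_A>4a_F$. Let $\mathcal B$ be the maximal dyadic cubes $B\subset F$ with
$$\sum_{A\in\mathcal A:\ \hat A\supseteq B}\frac1{\sigma(\hat A)}\int_Af\sigma>4a_F.$$
By Chebyshev's inequality, each family covers at most a quarter of $F$ in $\sigma$-measure. Each $B$ is the parent of some $A$, so $a_B\le4a_F$.

The *children* of $F$ are the cubes of $\mathcal B$, together with those cubes of $\mathcal A$ which lie in no cube of $\mathcal B$. Put $B^\circ=B$ for children of the first kind and $A^\circ=\hat A$ for children of the second kind. For a child $F'$ put
$$\gamma_{F'}=\frac1{\sigma(F'^\circ)}\int_{F'}f\sigma.$$
The parent of a child $A\in\mathcal A$ lies in no cube of $\mathcal B$. Therefore
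$$\sum_{F'}\gamma_{F'}1_{F'^\circ}\le8a_F,\qquad\sum_{F'}\gamma_{F'}\sigma(F'^\circ)\le a_F\sigma(F),\tag{5.2}$$
where the sums are over the children of $F$. Let $E_F$ be the part of $F$ outside its children, and define
$$\psi_F=f1_{E_F}+\sum_{F'}\gamma_{F'}1_{F'^\circ},\qquad f_{Q_0}=\psi_{Q_0},\qquad f_F=\psi_F-\gamma_F1_{F^\circ}\quad(F\ne Q_0).$$
Then $0\le\psi_F\le12a_F1_F$ holds $\sigma$-almost everywhere, and $f=\sum_Ff_F$. Each $f_F$ is supported in $3F$, and $\int f_F\,\sigma=0$ for $F\neq Q_0$.

The family $\mathcal F$ is $\sigma$-sparse, and for every function $k$,
$$\int|f_F||k|\,\sigma\lesssim a_F\,\sigma(F)\inf_FM_\sigma k.$$
So (2.6) and duality give, for every $\mathcal F'\subset\mathcal F$,
$$\Big\|\sum_{F\in\mathcal F'}|f_F|\Big\|_{L^p(\sigma)}^p\lesssim\sum_{F\in\mathcal F'}a_F^p\,\sigma(F)\lesssim\|f\|^p_{L^p(\sigma)}.\tag{5.3}$$

For a dyadic side length $t\le\ell(Q_0)$ we have
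$$f^t:=\sum_{\ell(F)\ge t}f_F=\sum_{\ell(F)\ge t}\psi_F^t,\qquad\psi_F^t:=\psi_F-\sum_{F':\ \ell(F')\ge t}\gamma_{F'}1_{F'^\circ}.\tag{5.4}$$
The function $\psi_F^t$ is non-negative and vanishes on every child of $F$ of side at least $t$. Hence on each dyadic cube of side $t$ at most one $\psi_F^t$ is nonzero. Moreover $f^t\sigma$ and $f\sigma$ have the same integral over every such cube. It follows that
$$M_s(f^t\sigma)\lesssim M(f\sigma)\qquad\text{for }s\ge t/2.\tag{5.5}$$

Decompose $g=\sum_{G\in\mathcal G}g_G$ in the same way with respect to $\omega$. Let $b_G$ be the $\omega$-average of $g$ on $G$, and put $\mu_G=b_G^{p'}\omega(G)$.

### Boundedness of the singular integral

Split the pairs $(F,G)$ according to which cube is larger. With $g^{2\ell(Q_0)}=0$,
$$\int T(f\sigma)\,g\,\omega=\sum_G\int T(f^{\ell(G)}\sigma)\,g_G\,\omega+\sum_F\int T^*(g^{2\ell(F)}\omega)\,f_F\,\sigma.$$
By symmetry it suffices to bound $\sum_G|\int T(f^{t}\sigma)\,g_G\,\omega|$, where $t=t(G)$ is $\ell(G)$ or $2\ell(G)$.

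For $\phi$ supported in $Q_0$, the smoothness of the kernel and the cancellation of $g_G$ give
$$\Big|\int T(1_{(9G)^c}\phi\sigma)\,g_G\,\omega\Big|\lesssim\int M_{\ell(G)}(\phi\sigma)\,|g_G|\,\omega.\tag{5.6}$$
For $G=Q_0$ the left side is zero. As a consequence,
$$\Big|\int T(1_{9G}\,\phi\sigma)\,g_G\,\omega\Big|\lesssim\int\mathcal T\phi\,|g_G|\,\omega.\tag{5.7}$$

By (5.5), (5.6) and the analogue of (5.3) for $g$, the functions $f^t1_{(9G)^c}$ contribute at most a multiple of
$$\int M(f\sigma)\sum_G|g_G|\,\omega\lesssim\|f\|_{L^p(\sigma)}\|g\|_{L^{p'}(\omega)}.$$

It remains to treat $f^t1_{9G}$. Write $G\sim F$ if $\ell(F)\ge t(G)$ and $\psi_F^{t(G)}$ is not identically zero on $9G$. Only boundedly many dyadic cubes of side $t(G)$ meet $9G$. So each $G$ is related to boundedly many $F$.

For a child $F'$ of $F$, let $\mathcal G(F')$ consist of the $G\sim F$ such that $\ell(F')\ge t(G)$ and $F'^\circ$ meets $9G$. In that case $F'^\circ$ contains one of the boundedly many cubes just mentioned. So (5.2) gives, for fixed $G\sim F$,
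$$\sum_{F':\ G\in\mathcal G(F')}\gamma_{F'}\lesssim a_F.\tag{5.8}$$

By (5.4) and (5.7), the total contribution of a fixed $F$ is at most a multiple of
$$\int\mathcal T\psi_F\sum_{G\sim F}|g_G|\,\omega+\sum_{F'}\gamma_{F'}\int\mathcal T1_{F'^\circ}\sum_{G\in\mathcal G(F')}|g_G|\,\omega.$$
Put $\nu_F=\sum_{G\sim F}\mu_G$. By (5.1) and the analogue of (5.3), the first term is $\lesssim a_F\sigma(F)^{1/p}\nu_F^{1/p'}$. The second is at most a multiple of
$$\sum_{F'}\gamma_{F'}\sigma(F'^\circ)^{1/p}\Big(\sum_{G\in\mathcal G(F')}\mu_G\Big)^{1/p'}\le\Big(\sum_{F'}\gamma_{F'}\sigma(F'^\circ)\Big)^{1/p}\Big(\sum_{F'}\gamma_{F'}\sum_{G\in\mathcal G(F')}\mu_G\Big)^{1/p'}.$$
By (5.2) and (5.8), this too is $\lesssim a_F\sigma(F)^{1/p}\nu_F^{1/p'}$. Finally,
$$\sum_Fa_F\sigma(F)^{1/p}\nu_F^{1/p'}\lesssim\Big(\sum_Fa_F^p\sigma(F)\Big)^{1/p}\Big(\sum_G\mu_G\Big)^{1/p'}\lesssim\|f\|_{L^p(\sigma)}\|g\|_{L^{p'}(\omega)}.$$
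This proves Theorem 1.6. ∎

## 6. Maximal truncations: Proof of Theorem 1.8

Let $H$ have kernel $1/(y-x)$. As in [RT, RS], one weight will be of Cantor type and the other will live on residual intervals. We place these intervals so that $H\sigma$ has no cancellation over $L$ consecutive scales, and is then cancelled by the next $L$ scales.

### Construction of the weights

Fix a large integer $L$. Let $N=\lceil4^{Lp}\rceil$, and let $\epsilon>0$ be sufficiently small in terms of $L$ and $p$. Put $\xi_i=2^{-i-1}$ for $1\le i\le L$, and $\xi_i=-2^{-i-1}$ for $L<i\le2L$.

Generation $0$ consists of $[0,1]$, with $\sigma([0,1])=1$. An interval $I$ of generation less than $N$ has children $I_1,\dots,I_{2L}$ and a residual interval $R(I)$, all of length $\epsilon|I|$. The center of $I_i$ is $x_I+\xi_i|I|$, and the center of $R(I)$ is $x_I$. These $2L+1$ intervals are at mutual distances $\gtrsim4^{-L}|I|$. With $\beta=(1-4^{-L})^{-1}$, set
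$$\sigma(I_i)=\beta\,2^{-i}\sigma(I),\qquad\omega(R(I))=N^{-1}|I|^p\sigma(I)^{1-p}.$$
The weight $\sigma$ is constant on each interval of generation $N$, and $\omega$ is constant on each residual interval. Both vanish elsewhere. Below, $I$ always has generation less than $N$.

Write $D_I=\sigma(I)/|I|$. Then $\sigma(I_i)\le\frac23\sigma(I)$ and $D_{I_i}\ge4^{-L}\epsilon^{-1}D_I$. For $x\in R(I)$ and small $\epsilon$,
$$\int_{I_i}\frac{\sigma(y)\,dy}{y-x}=2\beta D_I\big(\operatorname{sgn}\xi_i+O(4^L\epsilon)\big),\qquad\int_{I^c}\frac{\sigma(y)\,dy}{|y-x|}\lesssim4^L\sum_{J\supsetneq I}D_J\le D_I,\tag{6.1}$$
where $J$ runs over the ancestors of $I$.

### Unboundedness of the maximal truncation

Truncating at $t=2^{-L-1}|I|$ in (6.1) gives $H_\sharp\sigma\gtrsim LD_I$ on $R(I)$. Therefore
$$\int(H_\sharp\sigma)^p\,\omega\gtrsim\frac{L^p}N\sum_I\sigma(I)=L^p\,\sigma(\mathbb R).\tag{6.2}$$

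### Boundedness of the Hilbert transform and the maximal function

**6.3. Proposition.** *For these weights, the four testing constants are bounded independently of $L$.*

*Proof.* Fix an interval $Q$. Call $I$ *full* if $I\subset Q$. Call it *cut* if it meets $Q$ and is not full. A cut interval contains an endpoint of $Q$, so the cut intervals form two chains. We will use that if positive numbers $\lambda_k$ satisfy $\lambda_{k+1}\le\frac23\lambda_k$, then for $s>1$ and $A\geq 0$,
$$\sum_k\min\{A,\lambda_k\}^s\lambda_k^{1-s}\lesssim A.\tag{6.4}$$

Let $\Phi=|H(1_Q\sigma)|+M(1_Q\sigma)$. If $I$ is full, the main terms in (6.1) cancel. Also $M(1_I\sigma)\lesssim D_I$ on $R(I)$. Hence $\Phi\lesssim D_I$ on $R(I)$. The full intervals thus contribute to $\int_Q\Phi^p\omega$ at most a multiple of
$$\frac1N\sum_{I\subset Q}\sigma(I)\le\sigma(Q).$$
If $I$ is cut, then for $x\in R(I)$,
$$\Phi(x)\lesssim\int_Q\frac{\sigma(y)\,dy}{|y-x|}\lesssim\frac{4^L}{|I|}\min\{\sigma(Q),\sigma(I)\}.$$
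Since $4^{Lp}\le N$, (6.4) shows that the cut intervals contribute $O(\sigma(Q))$. So $\mathfrak M+\mathfrak T\lesssim1$.

The dual conditions need no cancellation. Since $\omega(R(I))/|I|=N^{-1}D_I^{1-p}$, for small $\epsilon$ we have
$$\omega(I)\le2\,\omega(R(I)),\qquad\frac{\omega(I_i)}{|I_i|}\le\frac12\,\frac{\omega(I)}{|I|}.$$
In particular $\sigma(I)|I|^{-p'}\approx(N\omega(I))^{1-p'}$. For $y$ in the support of $\sigma$,
$$|H(1_Q\omega)(y)|+M(1_Q\omega)(y)\lesssim\int_Q\frac{\omega(x)\,dx}{|y-x|}\lesssim4^L\sum_{I\ni y}\frac{\omega(Q\cap I)}{|I|}.$$
The densities of $\omega$ decay geometrically. So, at the cost of a constant, we may keep only the cut intervals and the maximal full intervals in this sum. The two chains are $\sigma$-sparse, and the maximal full intervals are disjoint. By (2.6), the $p'$-th power of the $L^{p'}(\sigma)$ norm is at most a multiple of
$$4^{Lp'}N^{1-p'}\sum\omega(Q\cap I)^{p'}\omega(I)^{1-p'},$$
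with the sum over the intervals we kept. The factor in front is at most $1$. The sum is $O(\omega(Q))$, by disjointness and (6.4). So $\mathfrak M^*+\mathfrak T^*\lesssim1$. ∎

By Theorem 1.6 and Remark 2.1, inequalities (1.1)–(1.3) hold for these weights uniformly in $L$.

We finish with a gliding hump, as in [RS]. Translate the $L$-th pair by $3^L$, and add the translates over all large $L$. Each translated weight has total mass at most $1$. Between different copies, $H$, its truncations and $M$ are all dominated by the positive operator with kernel $|x-y|^{-1}$. These interactions have total norm at most
$$C\sum_{L\ne L'}3^{-\max\{L,L'\}}<\infty.$$
So the resulting pair satisfies (1.1)–(1.3). Applying (6.2) to the indicator of the $L$-th copy and letting $L\to\infty$ shows that $H_\sharp(\cdot\,\sigma)$ is unbounded. ∎
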